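\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\CP}{{\mathbb C}P^2}
\newcommand{\Nn}{{\mathcal N}}
\newcommand{\Ss}{{\mathcal S}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\intt}{{\rm int\,}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\rmax}{\operatorname{\widetilde{max}}}
\newcommand{\less}{{\smallsetminus}}
\newcommand{\la}{{\lambda}}
\newcommand{\om}{{\omega}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\rd}{{\rm d}}
\newcommand{\dc}{{\rm d}^{\rm c}}
\newcommand{\ddc}{{\rm dd}^{\rm c}}
\newcommand{\dJ}{{\rm d}^{J}}
\newcommand{\MS}{{\medskip}}
\newcommand{\NI}{{\noindent}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
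\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A direct proof of the Hofer conjecture on symplectic ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a new proof of McDuff's theorem that the sequences $\Nn(a,b)$ decide when one open
$4$-dimensional ellipsoid embeds symplectically in another. Both directions come from
Gromov's plane curves through points that are made to collide. The areas of these curves
give the obstructions, and inflating along a single irreducible component gives the
embeddings. No Seiberg--Witten theory, embedded contact homology or ball packing is used.
\end{abstract}

\maketitle

\section{Introduction}

For real $a,b>0$ let $E(a,b):=\{(z,w)\in\C^2:\frac{|z|^2}a+\frac{|w|^2}b\le1\}$, with the
standard symplectic form. List the numbers $ia+jb$, where $i,j\in\N=\{0,1,\dots\}$, with
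multiplicity as $0=\Nn_0(a,b)\le\Nn_1(a,b)\le\cdots$, and write
$\Nn(a,b)\preccurlyeq\Nn(c,d)$ if $\Nn_k(a,b)\le\Nn_k(c,d)$ for every $k$. This note gives
a direct proof of the following result, conjectured by Hofer and proved by McDuff \cite{MH}.

\begin{thm}\label{thm:hof}
The open ellipsoid $\intt E(a,b)$ embeds symplectically in $E(c,d)$ if and only if
$$
\Nn(a,b)\preccurlyeq\Nn(c,d).
$$
\end{thm}

The shortest earlier proof we know is the version of McDuff's argument in Hutchings' survey
\cite{Hs}. It is a quick deduction from four substantial theorems: the monotonicity of ECH
capacities \cite{H}, the solution of the ball packing problem, the equivalence of ellipsoid
embeddings with ball packings \cite{M,MO}, and the connectedness of spaces of ellipsoid
embeddings \cite{M}. Each was proved using Seiberg--Witten theory. In \cite{MH} the first is
replaced by combinatorics and the other three remain. Later Hutchings \cite{He} removed
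Seiberg--Witten theory from the ``only if'' half, using Gromov's plane curves, neck
stretching and the ECH index.

The proof below needs none of these four theorems, nor weight expansions or Cremona moves.
It takes from the literature only the classical facts about closed $J$-holomorphic curves
listed at the start of \S\ref{s:curves}. To a $J$-curve in $\CP$ we attach two numbers: its
order $s$ at the origin, weighted by $a,b$, and its area $t$ for a form that makes
$\C^2$ a copy of $\intt E(c,d)$. There are three steps.
\begin{itemize}
\item Letting point constraints collide gives, for each $k$, a curve with
$s\ge\Nn_k(a,b)$ and $t\le\Nn_k(c,d)$ (Lemma \ref{le:exist}). With Stokes' theorem this
proves necessity.
\item For generic $J$, each irreducible curve satisfies the opposite inequalities for some
$k$ (Lemma \ref{le:generic}).
\item Inflation along one irreducible curve embeds $E(\la a,\la b)$ whenever
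\begin{equation}\label{eq:window}
\la\,\frac{ab}{cd}<\frac st<\frac1\la
\end{equation}
(Propositions \ref{prop:infl} and \ref{prop:limit}).
\end{itemize}
If $\Nn(a,b)\preccurlyeq\Nn(c,d)$ and $\la<1$, the first step with $k$ large gives a curve
having a component that satisfies the left inequality in \eqref{eq:window}, and the second
step gives the right one. We never have to control the homology class or the singularities
of this component. That is why gauge theory can be avoided.

\begin{example}
Let $(a,b)=(4,1)$ and $(c,d)=(2,2)$. In the chart $(z,w-z^2)$ the conic $w=z^2$ has
$s=t=4$, so \eqref{eq:window} holds for all $\la<1$. This curve accounts for the well known
full filling of $E(2,2)$ by $E(4,1)$.
\end{example}

\begin{rmk}
(i) Ellipsoids were constructed from symplectic curves with prescribed singularities by
Opshtein \cite{Op} and McDuff--Siegel \cite{MSi}. K\"ahler versions, using weighted Seshadri
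constants or potentials with poles, are due to Entov--Verbitsky \cite{EV}, Luef--Wang
\cite{LW} and Evans \cite{E}. For algebraic curves the ratio $s/t$, and the role of a single
irreducible curve, are studied in \cite{DHKRS}.

\NI (ii) Inflation that keeps a given $J$ tame goes back to McDuff \cite{Mt}; see
\cite{CPP}. Our construction imitates the gluing of a positive current to a K\"ahler form
near a subvariety, as in Demailly--P\u aun \cite{DP}. The weights $(d,d-c)$ at infinity and
the final nesting of embeddings come from \cite{M}. In Lemma \ref{le:exist} the lattice count
is essentially that of \cite[\S2]{MH}, and the grid of points is Hartshorne's deformation of
a monomial ideal \cite{Ha}.
\end{rmk}

\section{Curves}\label{s:curves}

An {\bf irreducible $J$-curve} is the image of a nonconstant $J$-holomorphic map from a closed
connected Riemann surface. Its genus $g$ is that of its normalization. A {\bf $J$-curve} is a
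finite sum of irreducible ones with positive integer coefficients. We use the following facts.
\begin{itemize}
\item[(A)] If $J$ on $\CP$ is tamed by a K\"ahler form, any $n(n+3)/2$ points lie on a
$J$-curve of degree $n$. Any sequence of $J$-curves of degree $n$ has a subsequence that
converges, as currents and as sets, to a $J$-curve of degree $n$. See Gromov
\cite[0.2.B and 1.5]{G}; cf.\ \cite[\S4]{He}.
\item[(B)] Let $J$ be tame on a closed symplectic $4$-manifold and let $U$ be open. For a
residual set of the tame $J'$ that equal $J$ outside $U$, every irreducible $J'$-curve $C$
meeting $U$ has $c_1(C)+g-1\ge0$. See \cite[Chapter 4]{W}.
\item[(C)] An irreducible $J$-curve $C$ in a $4$-manifold has finitely many singular points,
and $C\cdot C-c_1(C)\ge2g-2$. Each singular point is the center of a $C^1$ chart, with complex
linear derivative at that point, in which $C$ is a complex analytic curve. See \cite{MW} and
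\cite[Appendix E]{MS}.
\end{itemize}

From now on $c\le d$, $E:=E(a,b)$ and $\la E:=E(\la a,\la b)$. Put
$\dJ u:=-\frac1{4\pi}\rd u\circ J$, and write $\dc$ when $J$ is the standard structure $J_0$.
We scale the standard form to be $\om_0:=\ddc(|z|^2+|w|^2)$. The Fubini--Study form is
$\ddc\ell$, where $\ell:=\log(1+|z|^2+|w|^2)$. Fix a smooth convex function $\kappa$ with
$\kappa(x)=\max(0,x)$ for $|x|\ge1$, and put $\rmax(u,u'):=u+\kappa(u'-u)$. This regularized
maximum is (strictly) plurisubharmonic if $u$ and $u'$ are.

A {\bf toric potential} is a smooth strictly plurisubharmonic function $u=U(|z|^2,|w|^2)$ on
$\C^2$. The partial derivatives $U_1,U_2$ are then positive, and the action-angle map
$$
m_u:(\C^2,\ddc u)\to(\C^2,\om_0),\qquad m_u(z,w):=\bigl(z\sqrt{U_1},\,w\sqrt{U_2}\bigr),
$$
is a symplectic embedding. Indeed it pulls $\dc(|z|^2+|w|^2)$ back to $\dc u$, and it is
injective because $(|z|^2U_1,|w|^2U_2)$ is the gradient of a strictly convex function of
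$(\log|z|^2,\log|w|^2)$, and similarly on the axes.

The target is described by the toric potential
$$
\Phi:=\log\bigl((1+|z|^2)^c+(1+|w|^2)^d\bigr),\qquad \om:=\ddc\Phi.
$$
If $(z',w')=m_\Phi(z,w)$ then
$1-\frac{|z'|^2}c-\frac{|w'|^2}d=e^{-\Phi}\bigl((1+|z|^2)^{c-1}+(1+|w|^2)^{d-1}\bigr)$, which
is positive and tends to $0$ at infinity. So $m_\Phi$ is proper as a map to $\intt E(c,d)$, and
\begin{equation}\label{eq:target}
(\C^2,\om)\cong\intt E(c,d).
\end{equation}

The domain is described by the following function on $\C^2\less0$:
$$
\psi:=\min_{r\in\R}\bigl(r+e^{-r/a}|z|^2+e^{-r/b}|w|^2\bigr).
$$
The bracket is jointly convex in $(r,\log|z|^2,\log|w|^2)$, so $\psi$ is plurisubharmonic. The
minimizer $r$ is a smooth function of $(|z|^2,|w|^2)$, and
\begin{equation}\label{eq:psi}
\frac{e^{-r/a}|z|^2}a+\frac{e^{-r/b}|w|^2}b=1,\qquad
\rd\psi=e^{-r/a}\rd|z|^2+e^{-r/b}\rd|w|^2.
\end{equation}
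Hence $\psi=\log\max(|z|^{2a},|w|^{2b})+O(1)$, and $\dc\psi=\dc(|z|^2+|w|^2)$ at the points
of $\partial E$.

\MS
Let $J$ be an $\om$-tame almost complex structure on $\C^2$ that equals $J_0$ outside a compact
set. It extends to $\CP=\C^2\cup L$. There it is tamed by the K\"ahler form
$\ddc\rmax(\Phi,(d+1)\ell-M)$ for large $M$, so (A) applies. We assume given a $J$-holomorphic
chart $(z,w)$ centered at some point $p\in\C^2$. We call $J$ {\bf admissible} if $J=J_0$ near
$0$, and for admissible $J$ we use the standard chart at $p=0$. At the point $q\in L$ on the
$z$-axis we use the chart $(x,y):=(1/z,w/z)$.

For a nonzero holomorphic germ $f=\sum f_{ij}x^iy^j$ and $\alpha,\beta\ge0$ put
$$
\nu_{\alpha,\beta}(f):=\min\{i\alpha+j\beta:f_{ij}\ne0\}.
$$
If $C$ is a $J$-curve of degree $n$, with local equations $f_p,f_q$ in the two charts, define
$$
\ord C:=\nu_{b,a}(f_p),\qquad \area C:=nd-\nu_{d,d-c}(f_q).
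$$
Both are additive in $C$, and both vanish for $C=L$.

\begin{lemma}\label{le:stokes}
Let $C\ne L$ be an irreducible $J$-curve of degree $n$, order $s$ and area $t$.
\begin{itemize}
\item[(i)] The integral of $\dc\psi$ over small circles around $p$, one on each branch of $C$,
tends to $s$ as the circles shrink.
\item[(ii)] $t=\int_{C\less L}\om\ge nc$.
\item[(iii)] Near $p$ we have $\log|f_p|^2\le\frac s{ab}\psi+O(1)$. If $f$ is a local equation
of $C$ at a point of $L$, then $\log|f|^2+n\ell\le\frac t{cd}\Phi+O(1)$ near that point.
\end{itemize}
\end{lemma}

\begin{proof}
Parametrize a branch by $\zeta$, and suppose that the two coordinates vanish on it to orders
$k,l$. The Newton polygon of an irreducible germ has at most one edge, here from $(l,0)$ to
$(0,k)$. So the branch contributes $\min(l\alpha,k\beta)$ to $\nu_{\alpha,\beta}$, where for
a coordinate axis the infinite term is omitted. Also, if $u=m\log|\zeta|^2+O(1)$ is subharmonic
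on a punctured disc, then $\int_{|\zeta|=r}\dc u\to m$ as $r\to0$, because the mean of $u$ on
this circle is convex in $\log r$. This gives (i), since
$\psi=\min(ka,lb)\log|\zeta|^2+O(1)$ on a branch at $p$.

Likewise, by Stokes' theorem, $\int_{C\less L}\om$ is the sum of the coefficients of
$-\log|\zeta|^2$ in $\Phi$ over the branches of $C$ at $L$. The corresponding sum for $\ell$ is
$C\cdot L=n$. The function $\Phi-d\cdot\ell$ is bounded away from $q$, and near $q$ it is
$\log\max(|x|^{2(d-c)},|y|^{2d})+O(1)$. This gives the equality in (ii). The inequality
follows from $\Phi\ge c\ell-O(1)$.

A germ is bounded by a constant times the maximum of finitely many of its monomials, so in
(iii) we may treat one monomial at a time. At $p$ use $|z|^2=O(e^{\psi/a})$ and
$|w|^2=O(e^{\psi/b})$. At $q$ we must bound $|x^iy^jz^n|^2$ when $x^iy^j$ occurs in $f_q$. We
have $|z|^2\le e^{\Phi/c}$ and $|w|^2\le e^{\Phi/d}$. If $i+j\le n$ the expression is
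$|z^{n-i-j}w^j|^2\le e^{t\Phi/cd}$, because $(n-i-j)d+jc\le t$. If $i+j>n$ it is at most
$\max(1,|w|)^{2n}\le e^{n\Phi/d}$, which suffices by (ii). At other points of $L$ we have
$n\ell=n\Phi/d+O(1)$, and (ii) applies again.
\end{proof}

The sequences $\Nn$ enter by counting monomials. At $q$ we use the following observation. For
$i+j\le n$ put $h:=n-i-j$. Then
\begin{equation}\label{eq:flip}
id+j(d-c)\ge nd-t\quad\Longleftrightarrow\quad hd+jc\le t.
\end{equation}

\begin{lemma}\label{le:exist}
For every $k\ge1$ there is a $J$-curve $C$ with $\ord C\ge\Nn_k(a,b)$ and
$\area C\le\Nn_k(c,d)$.
\end{lemma}

\begin{proof}
Put $s:=\Nn_k(a,b)$, $t:=\Nn_k(c,d)$, $n:=\lfloor t/c\rfloor\ge1$, and consider the subsets
$$
S_p:=\{ib+ja<s\},\qquad S_q:=\{id+j(d-c)<nd-t\}
$$
of $\N^2$. Then $|S_p|\le k$. Since $nd-t\le n(d-c)$, the set $S_q$ lies in the triangle
$i+j\le n$, which has $n(n+3)/2+1$ lattice points. There are at least $k+1$ pairs
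$(h,j)\in\N^2$ with $hd+jc\le t$, and all have $h+j\le n$. By \eqref{eq:flip} they give points
of the triangle outside $S_q$. Hence $|S_p|+|S_q|\le n(n+3)/2$.

By (A), for small $\eps>0$ there is a $J$-curve $C_\eps$ of degree $n$ through the points
$\eps S_p$ in the chart at $p$ and the points $\eps S_q$ in the chart at $q$. Let $C$ be a limit
of these curves as $\eps\to0$. On a small fixed neighborhood of $p$, the Weierstrass polynomials
$f_\eps$ of $C_\eps$ with respect to a generic linear projection converge uniformly to a local
equation $f$ of $C$. If $(i,j)\in S_p$ then $f_\eps(i'\eps,j'\eps)=0$ for all $0\le i'\le i$
and $0\le j'\le j$. So, integrating over a small fixed torus, the residue theorem gives
$$
\oint\!\!\oint\frac{f_\eps(z,w)\,\rd z\,\rd w}
{z(z-\eps)\cdots(z-i\eps)\;w(w-\eps)\cdots(w-j\eps)}=0.
$$
In the limit $f_{ij}=0$. Thus $\ord C\ge s$. The same argument at $q$ gives $\area C\le t$.
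\end{proof}

\begin{lemma}\label{le:generic}
Let $J$ be admissible. After an arbitrarily small perturbation of $J$ in the shell
$U:=\{1<|z|^2+|w|^2<2\}$, every irreducible $J$-curve $C$ satisfies
$\ord C\le\Nn_k(a,b)$ and $\area C\ge\Nn_k(c,d)$ for some $k$.
\end{lemma}

\begin{proof}
If $0\notin C$ take $k=0$. Otherwise $C$ meets $U$, since it is connected and meets $L$.

Suppose first that $a,b,c,d$ are rational and $c<d$. Blow up repeatedly over $p$ and $q$,
following the Euclidean algorithm, until $\nu_{b,a}$ and $\nu_{d,d-c}$ become positive multiples
of the orders of vanishing along two exceptional curves. Since $J=J_0$ near $p$ and $q$, it lifts
to the resulting surface, where it is tamed by a form equal to $\om$ near $\overline U$. Choose
$J$ as in (B). Let $n$ be the degree of $C$, let $m_1,m_2,\dots$ be the multiplicities of its
successive proper transforms at the centers of the blowups, and let $\widetilde C$ be the last
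proper transform. By (C) and (B),
$$
n^2+3n-\sum m_h(m_h+1)=\widetilde C\cdot\widetilde C+c_1(\widetilde C)
\ge2\bigl(c_1(\widetilde C)+g-1\bigr)\ge0.
$$
So $k+k'\le n(n+3)/2$, where $k$ and $k'$ are the sums of $m_h(m_h+1)/2$ over the centers lying
above $p$ and $q$ respectively.

Require of a germ $f$ at $p$ that it vanish to order at least $m_1$, that its pullback divided
by the $m_1$th power of the exceptional equation vanish to order at least $m_2$ at the next
center, and so on. These are $k$ linear conditions. They force $f$ to vanish along each
exceptional curve at least as much as $f_p$ does, so that $\nu_{b,a}(f)\ge\ord C$. Some nonzero
combination of the $k+1$ monomials of lowest weight satisfies them. Hence
$\ord C\le\Nn_k(a,b)$.

In the same way, $k'$ linear conditions at $q$ force $\nu_{d,d-c}(f)\ge nd-\area C$. The
polynomials in $x,y$ of degree at most $n$ that satisfy them form a space of dimension at least
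$n(n+3)/2+1-k'\ge k+1$, so at least $k+1$ monomials occur in them. By \eqref{eq:flip} there are
at least $k+1$ pairs $(h,j)$ with $hd+jc\le\area C$. Hence $\Nn_k(c,d)\le\area C$.

By Baire's theorem one $J$ works for all rational $a,b,c,d$ with $c<d$. For a fixed curve $C$ the
integer $k$ is at most $n(n+3)/2$, and both sides of both inequalities are continuous in
$(a,b,c,d)$. The general case follows by passing to a limit.
\end{proof}

The last lemma of this section is the usual smoothing of singular points.

\begin{lemma}\label{le:smooth}
Let $J$ be admissible and $C$ an irreducible $J$-curve. After an arbitrarily $C^0$-small
perturbation of $J$ near finitely many points of $\C^2\less0$, there is an irreducible $J$-curve
with the same order and area that has no singular point in $\C^2\less0$.
\end{lemma}

\begin{proof}
Near a singular point in $\C^2\less0$, write $C=\{f=0\}$ in the chart given by (C), with $f$
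holomorphic and reduced. Let $\rho$ be a cutoff function supported in a small ball and equal to
$1$ near its center. Replace $C$ in this ball by $\{f=\eps\rho\}$. If first the ball and then
$\eps>0$ are small, this is a $C^1$ surface whose oriented tangent planes are as close as we
like to $J$-complex lines. Do this at each such point, make the surface smooth by a $C^1$-small
change in the balls, and discard any component that lies inside a ball. Rotation by a right
angle in the tangent and normal planes, for a $J$-Hermitian metric, is a complex structure along
the new part of the surface. It is close to $J$, and equals $J$ near the boundaries of the balls.
Extend it to a small perturbation of $J$ in the balls. The degree and the germs at $p$ and $q$
have not changed.
\end{proof}

\section{Proof of Theorem \ref{thm:hof}}

For $\la\ge0$ let $\Ss_\la$ be the set of symplectic forms on $\C^2\less0$ that equal $\om$ near
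infinity and equal $\ddc(u+\la\psi)$ near $0$ for some toric potential $u$. The pole $\la\psi$
leaves room for a copy of $\la E$. The embedding is built from the next two propositions.

\begin{prop}\label{prop:infl}
Let $J$ be admissible and let $C\ne L$ be an irreducible $J$-curve with no singular point in
$\C^2\less0$. If $s=\ord C$, $t=\area C$ and $\la>0$ satisfy \eqref{eq:window}, then some form
in $\Ss_\la$ tames $J$.
\end{prop}

\begin{proof}
Let $n$ be the degree of $C$. The surface $\Sigma:=C\cap(\C^2\less0)$ is smooth and connected.
All norms refer to the Fubini--Study metric. By \eqref{eq:window} we can choose $\tau$ and a
small $\eps\in(0,c)$ with
\begin{equation}\label{eq:choice}
\la s<(1-\eps)t,\qquad \frac{\la ab}s<\tau<(1-\eps)^2\,\frac{cd}t.
\end{equation}
Put $\Phi_\eps:=(1-\eps)\Phi+\eps^2\ell$ and $\om_\eps:=\ddc\Phi_\eps$. For small $\eps$ the
ratio $\om_\eps(\xi,J\xi)/|\xi|^2$ has a positive lower bound on all of $\C^2$.

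\MS\NI{\bf Step 1.} {\it There is a smooth function $F:\C^2\to\C$ that vanishes exactly on
$C\less L$, such that $\rd F$ is $J$-complex linear and nonzero along $\Sigma$, the form
$\frac1{2\pi}\rd\arg F-\dJ\log|F|^2$ is bounded on $\C^2\less C$, and}
\begin{equation}\label{eq:growth}
\log|F|^2\le\tfrac s{ab}\psi+O(1)\ \text{ near }0,\qquad
\log|F|^2\le\tfrac t{cd}\Phi+O(1)\ \text{ near infinity}.
\end{equation}

Cover $\CP$ by finitely many open sets on which $C$ has an equation $f_j=0$. Near $\{0\}\cup L$
use only reduced holomorphic equations. Elsewhere use smooth functions whose derivatives at the
points of $C$ are nonzero and $J$-complex linear. Then $\bar\partial_Jf_j=O(|f_j|)$ locally,
and the ratios $f_i/f_j$ extend continuously and without zeros across $C$. So the $f_j$ define a
continuous section of a line bundle with Chern class dual to $C$, that is, of $\Oo(n)$. Locally
this section is $e_jf_j$, where $e_j$ is a continuous frame of $\Oo(n)$. Choose smooth frames
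$e_j'$ with $|e_j'/e_j-1|<\frac12$ and a partition of unity $\rho_j$, and put
$F:=\sum\rho_je_j'f_j$. In local trivializations $|F|$ is comparable to $|f_j|$, and
$\bar\partial_JF=O(|F|)$.

Now regard $F$ as a function, using the standard trivialization over $\C^2$. The form in question
is $\frac1\pi{\rm Im}(\bar\partial_JF/F)$. Near $L$ it is unaffected by a holomorphic change of
trivialization, so it is bounded. Lemma \ref{le:stokes} (iii) gives \eqref{eq:growth}.

\MS\NI{\bf Step 2.} {\it Let $\rho$ be a cutoff function, equal to $1$ near $0$ and supported in
a ball on which $J=J_0$. There is a $1$-form $\gamma$ with compact support in $\C^2\less0$ such
that
$$
\Omega:=\om_\eps+\la\,\ddc(\rho\psi)+\rd\gamma
$$
tames $J$ on $\C^2\less0$ outside a compact set $Z\subset\C^2\less C$.}

The form $\Omega_1:=\om_\eps+\la\ddc(\rho\psi)$ tames $J$ near $0$ and near infinity. By Lemma
\ref{le:stokes} (i), (ii) and \eqref{eq:choice},
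$$
\int_\Sigma\Omega_1=(1-\eps)t+\eps^2n-\la s>0.
$$
Hence $\Sigma$ has a positive area form that agrees with $\Omega_1$ outside a compact set and has
the same integral. As $\Sigma$ is connected, this form is $\Omega_1+\rd\gamma_1$ for a compactly
supported $1$-form $\gamma_1$ on $\Sigma$. Extend $\gamma_1$ to $\C^2\less0$ with compact support.
Then $\Omega_1+\rd\gamma_1$ is positive on $T\Sigma$, and tames $J$ outside a compact set
$K\subset\C^2\less0$.

Let $\rho'\ge0$ have compact support in $\C^2\less0$ and equal $1$ on $K$. At points of $\Sigma$,
$$
\rd\dJ(\rho'|F|^2)(\xi,J\xi)=\tfrac1\pi\rho'\,|\rd F(\xi)|^2.
$$
This is nonnegative, and over $K\cap\Sigma$ it vanishes only for $\xi\in T\Sigma$. So if
$\gamma:=\gamma_1+R\,\dJ(\rho'|F|^2)$ with $R$ large, then $\Omega$ tames $J$ at every point of
$\Sigma$, as well as near $0$ and infinity. Since taming is an open condition, the claim follows.

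\MS\NI{\bf Step 3.} {\it Gluing $\Omega$ to $\eps\om_\eps$.}

On $\C^2\less C$ put $G:=(1-\eps)\Phi_\eps+\la\rho\psi$ and
$$
v:=\tau\log|F|^2-G,\qquad \alpha:=\tfrac\tau{2\pi}\rd\arg F-\dc G-\gamma.
$$
Then $\Omega+\rd\alpha=\eps\om_\eps$. The form $\beta:=\alpha-\dJ v$ is bounded, by Step 1 and
because $\gamma$ and $\dc G-\dJ G$ have compact support in $\C^2\less0$. Writing $X=\rd v(\xi)$
and $Y=\rd v(J\xi)$ and completing squares, we find
\begin{equation}\label{eq:square}
(\rd v\wedge\alpha)(\xi,J\xi)=\frac{X^2+Y^2}{4\pi}+X\beta(J\xi)-Y\beta(\xi)\ge-B|\xi|^2
\end{equation}
for a constant $B>0$.

By \eqref{eq:choice} and \eqref{eq:growth}, $v$ tends to $-\infty$ at $0$ and at infinity, as
well as along $\Sigma$. So the sets $\{v\ge{\rm const}\}$ are compact in $\C^2\less C$. Choose
$v_0$ so that $v>v_0$ on $Z$. Since $\Omega(\xi,J\xi)\ge\om_\eps(\xi,J\xi)$ near $0$ and
infinity, there is $\delta>0$ such that $\Omega(\xi,J\xi)\ge\delta|\xi|^2$ outside $\{v>v_0\}$
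and $\eps\om_\eps(\xi,J\xi)\ge\delta|\xi|^2$ everywhere. Take a smooth $\chi:\R\to[0,1]$ that
vanishes near $-\infty$, equals $1$ on $[v_0,\infty)$, and has $0\le\chi'\le\delta/(2B)$. The form
$$
\sigma:=\Omega+\rd\bigl(\chi(v)\alpha\bigr)
=\bigl(1-\chi(v)\bigr)\Omega+\chi(v)\,\eps\om_\eps+\chi'(v)\,\rd v\wedge\alpha
$$
is smooth and closed on $\C^2\less0$, and \eqref{eq:square} gives
$\sigma(\xi,J\xi)\ge\frac\delta2|\xi|^2$.

Near $0$ we have $\sigma=\ddc(\Phi_\eps+\la\psi)$. Outside a large ball, $\sigma=\om_\eps$ and
$J=J_0$. Replace $\sigma$ there by $\ddc\rmax(\Phi_\eps,\Phi-M)$ with $M$ large. Since
$\Phi-\Phi_\eps=\eps(\Phi-\eps\ell)\to\infty$, the result lies in $\Ss_\la$, and it still
tames $J$.
\end{proof}

\begin{prop}\label{prop:limit}
Let $0=\la_0<\la_1<\cdots$ tend to $1$, and let $\sigma_j\in\Ss_{\la_j}$, with $\sigma_0=\om$.
Suppose that for each $j$ the forms $\sigma_j$ and $\sigma_{j+1}$ tame a common almost complex
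structure. Then $\intt E$ embeds symplectically in $(\C^2,\om)$.
\end{prop}

\begin{proof}
Linear interpolation on the intervals $I_j:=[\la_j,\la_{j+1}]$ gives symplectic forms
$\sigma(\la)$, $0\le\la<1$. For $\la\in I_j$ they equal $\ddc(u_\la+\la\psi)$ near $B_j\less0$,
where $B_j$ is a small closed ball about $0$ and $u_\la$ is a piecewise linear path of toric
potentials. Choose a continuous piecewise linear function $M(\la)$ such that $\psi>1-M(\la)$
outside $\intt B_j$ for $\la\in I_j$. Then
$$
\hat u_\la:=u_\la+\la\rmax\bigl(\psi,-M(\la)\bigr)
$$
is a toric potential. Let $\hat\sigma(\la)$ equal $\ddc\hat u_\la$ on $B_j$ and $\sigma(\la)$
elsewhere. This is a continuous, piecewise smooth path of symplectic forms on $\C^2$. It starts
at $\om$, and for $\la\in I_j$ it equals $\om$ outside a fixed compact set. As $H^2_c(\C^2)=0$,
Moser's argument gives a piecewise smooth path of diffeomorphisms $g_\la$ with
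$g_\la^*\om=\hat\sigma(\la)$.

By \eqref{eq:psi}, the map $m_{\hat u_\la}$ sends $\partial B_j$ into
$\{|z|^2/a+|w|^2/b>\la\}$. It fixes $0$ and $\la E$ is connected, so the image of $\intt B_j$
contains $\la E$. We obtain symplectic embeddings
$$
\phi_\la:=g_\la\circ m_{\hat u_\la}^{-1}:\la E\to(\C^2,\om).
$$
For $j\ge1$ the restrictions of $\phi_\la$, $\la\in I_j$, to $\la_jE$ form an isotopy. Since
$\la_jE$ is compact and contractible, it extends to a Hamiltonian isotopy. So there is a
symplectomorphism $h_j$ of $(\C^2,\om)$ with $h_j\circ\phi_{\la_{j+1}}=\phi_{\la_j}$ on $\la_jE$.
Each of the embeddings $h_1\circ\dots\circ h_{j-1}\circ\phi_{\la_j}$ extends the previous one,
and their union embeds $\intt E$.
\end{proof}

It remains to put the pieces together.

\begin{proof}[\bf Proof of Theorem \ref{thm:hof}]
An embedding of $\intt E$ has open image, so by \eqref{eq:target} we may take the target to be
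$(\C^2,\om)$.

Suppose that $\phi:\intt E\to(\C^2,\om)$ is a symplectic embedding. Fix $k\ge1$ and $0<\mu<1$.
Choose an $\om$-compatible $J$ that equals $\phi_*J_0$ near $\phi(\mu E)$ and $J_0$ outside a
compact set, and use the chart $\phi^{-1}$ at $p=\phi(0)$. Let $C$ be the curve given by Lemma
\ref{le:exist}. For almost every $\la<\mu$ the holomorphic curve $D:=\phi^{-1}(C)\cap\la E$ has
smooth boundary. Let $\psi_\la$ be the function $\psi$ formed with $(\la a,\la b)$ in place of
$(a,b)$. With these weights $C$ has order $\la\ord C$. As $\psi_\la$ is plurisubharmonic, Lemma
\ref{le:stokes} and Stokes' theorem give, counting components with multiplicity,
$$
\la\ord C\le\int_{\partial D}\dc\psi_\la=\int_{\partial D}\dc(|z|^2+|w|^2)
=\int_D\om_0\le\area C.
$$
Thus $\la\Nn_k(a,b)\le\Nn_k(c,d)$. Now let $\la$ and $\mu$ tend to $1$.

Conversely, suppose that $\Nn(a,b)\preccurlyeq\Nn(c,d)$. Counting lattice points in a triangle
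shows that $\Nn_k(a,b)\sim\sqrt{2abk}$. Hence $ab\le cd$ and
\begin{equation}\label{eq:vol}
\lim_{k\to\infty}\frac{\Nn_k(a,b)}{\Nn_k(c,d)}=\sqrt{\frac{ab}{cd}}\ge\frac{ab}{cd}.
\end{equation}
Put $\la_j:=1-2^{-j}$ and $\sigma_0:=\om$, which tames $J_0$. Assume inductively that
$\sigma_j\in\Ss_{\la_j}$ tames an admissible $J$, and let $\la:=\la_{j+1}$. Perturb $J$ as in
Lemma \ref{le:generic}. By \eqref{eq:vol} and Lemma \ref{le:exist} with $k$ large, there is a
$J$-curve $C$ with
$$
cd\,\ord C>\la\,ab\,\area C.
$$
Both sides are additive, so some irreducible component satisfies this inequality too. It is not
$L$, so its area $t$ is positive. By Lemma \ref{le:generic} its order $s$ satisfies
$s\le\Nn_{k'}(a,b)\le\Nn_{k'}(c,d)\le t$ for some $k'$. Thus \eqref{eq:window} holds.

Perturb $J$ again as in Lemma \ref{le:smooth}. Both perturbations can be taken so small that $J$
is still admissible and tamed by $\sigma_j$. Proposition \ref{prop:infl} now gives a form
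$\sigma_{j+1}\in\Ss_{\la_{j+1}}$ that tames the same $J$. This completes the induction, and
Proposition \ref{prop:limit} provides the embedding.
\end{proof}

\end{document}
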